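\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\BH}{\mathcal B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\red}{\mathrm r}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ucp}{\mathrm{u.c.p.}}
\newcommand{\ccp}{\mathrm{c.c.p.}}

\title{Co-amenability and the ranges of nuclear $*$-homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\theta\colon A\to B$ be a nuclear $*$-homomorphism. We show that
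$\theta(A)$ need not be exact, or even locally reflexive. Consequently
the induced map on $A/\ker\theta$ need not be nuclear, even when $B$ is
the algebra of bounded operators on a Hilbert space. The example is a
unitary representation of a wreath product $(\Z/m\Z)\wr\F_2$. We also
construct a nonnuclear $*$-homomorphism on the reduced $C^*$-algebra of
this group which becomes nuclear on the full $C^*$-algebra. Thus the
hypothesis on the domain in Dadarlat's theorem on quotients of nuclear
maps cannot be removed.
\end{abstract}

\section{Introduction}

Nuclearity of a map between $C^*$-algebras is an approximation property
in the point-norm topology. It asks that the map be a limit of
completely positive contractions which factor through matrix algebras.
Suppose that a nuclear map $\theta\colon A\to B$ vanishes on an ideal
$J$. Is the induced map $A/J\to B$ nuclear? Dadarlat showed in 1997 that
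it is when $A$ is exact \cite[\S3]{Dad}, and this fact is used in the
ideal-related theory of nuclear maps \cite[\S3]{Gab}. Local reflexivity
of $A$ is enough, because it provides local liftings from $A/J$. For
$*$-homomorphisms on general domains the question has, to our knowledge,
remained open. When $B=\BH(\ell^2)$, it asks whether the range of a
nuclear representation is exact.

We give a negative answer. Below, $\F_n$ denotes the free group of rank
$n$.

\begin{theorem}[Nonexact range]\label{thm:main}
There are an integer $m\geq2$ and, for the group $W=(\Z/m\Z)\wr\F_2$, a
nuclear unital $*$-homomorphism $\theta\colon C^*(W)\to\BH(\ell^2)$
whose range is not locally reflexive.
\end{theorem}

\begin{corollary}[Quotients and factorizations]\label{cor:main}
There is a nuclear unital $*$-homomorphism
$\theta\colon C^*(\F_3)\to\BH(\ell^2)$ with the following properties.
\begin{enumerate}
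\item[\rm(a)] The range of $\theta$ is not exact, and the induced map
  $C^*(\F_3)/\ker\theta\to\BH(\ell^2)$ is not nuclear.
\item[\rm(b)] There is no factorization of $\theta$ by
  $*$-homomorphisms through a locally reflexive $C^*$-algebra.
\end{enumerate}
\end{corollary}

With a smaller target, nuclearity can also be lost on passing to an
exact quotient. The group $W$ is exact, being an extension of a free
group by an abelian group.

\begin{theorem}[Exact quotient]\label{thm:reduced}
For the same group $W$, there is a nonnuclear unital $*$-homomorphism
from $C^*_\red(W)$ into a $C^*$-algebra whose composition with the
quotient map $C^*(W)\to C^*_\red(W)$ is nuclear.
\end{theorem}

There is a parallel question for maps into von Neumann algebras, with
ultraweak instead of norm convergence. It amounts to Kirchberg's weak
exactness, which fails for the von Neumann algebra of a nonexact group
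by a theorem of Ozawa \cite{Oza}. This gives no information about
ranges, since every map into $\BH(\ell^2)$ that is unital and completely
positive is nuclear in the ultraweak sense. Wreath products underlie the
non-locally reflexive reduced group $C^*$-algebras of Dong and Dong
\cite{DD}, but there the acting group is nonexact. Zhao and Dong have
recently constructed a locally reflexive $C^*$-algebra that is not exact
\cite{ZD2}, so the conclusion of Theorem~\ref{thm:main} is stronger than
nonexactness.

Our proof of nuclearity resembles the co-amenability transfer of Zhao and
Dong \cite{ZD1}. Using results of Bannon, Marrakchi, and Ozawa
\cite{BMO} and of Anantharaman-Delaroche \cite{AD}, they factor the
identity of a bidual approximately through matrices over a co-amenable
subalgebra. They then modify the incoming map and return to the
$C^*$-algebra by Kaplansky density. We modify the incoming map so that
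it factors through prescribed representations. This approximates the
Koopman representation of a Bernoulli shift, in norm, by maps that
factor through periodic orbits. We then twist by a cocycle with values
in a group $G$. The cocycle has finite holonomy on the chosen orbits, so
the twisted representation is still nuclear. Residual finiteness of $G$
obstructs local reflexivity of its range, by an argument that goes back
to Wassermann \cite{Was}.

The construction of $G$ is closest to Osajda's construction of
residually finite nonexact groups \cite{Osa}, which combines small
cancellation labellings of graphs with virtual specialness. Our
labellings have to equidistribute to a Bernoulli measure, whereas a
small cancellation labelling must omit certain words. We therefore use
independent labels, following Gromov \cite{Gro} (see also \cite{ArD}),
and impose the relations by Dehn filling.

\section{Nuclear maps and local reflexivity}

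Apart from ideals, all $C^*$-algebras and $*$-homomorphisms are unital.
The symbol $\otimes$ between $C^*$-algebras denotes the minimal tensor
product. We write $\ucp$ for unital completely positive and $\ccp$ for
contractive completely positive.

\begin{definition}
A $\ccp$ map $\theta\colon A\to B$ is \emph{nuclear} if it is a
point-norm limit of maps $\psi\circ\varphi$, where
$\varphi\colon A\to E$ and $\psi\colon E\to B$ are $\ccp$ and $E$ is a
finite-dimensional $C^*$-algebra.
\end{definition}

A $C^*$-algebra is exact if and only if it has a faithful nuclear
representation \cite[Theorem~3.9.1]{BO}. A $C^*$-algebra $C$ is
\emph{locally reflexive} if the inclusion of each finite-dimensional
operator system in $C^{**}$ is a point-ultraweak limit of $\ucp$ maps
into $C$ \cite{EH}. This property is inherited by subalgebras and
quotients, and every exact $C^*$-algebra has it by a theorem of
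Kirchberg; see \cite[Chapter~9]{BO}.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[\rm(i)] Let $J$ be an ideal of a locally reflexive $C^*$-algebra
  $C$. Every state on $C\otimes D$ that vanishes on $J\otimes1$ factors
  through $(C/J)\otimes D$.
\item[\rm(ii)] Let $B\subset\BH(\mathcal H)$, let $\theta\colon A\to B$
  be a nuclear $*$-homomorphism, and let $\pi\colon D\to B'$ be a
  $*$-homomorphism. Then $a\otimes d\mapsto\theta(a)\pi(d)$ extends to a
  representation of $A\otimes D$.
\item[\rm(iii)] Let $(\kappa_n)_{n\geq1}$ be representations of $A$, and
  put $I_n=\ker\kappa_1\cap\dots\cap\ker\kappa_n$. Every $\ucp$ map
  $\beta\colon A\to M_d$ that vanishes on $\bigcap_nI_n$ is a pointwise
  limit of $\ucp$ maps each of which vanishes on some $I_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the state vanishes on $J\otimes D$ by the Cauchy--Schwarz
inequality. Since $C$ is locally reflexive, $J\otimes D$ is the kernel
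of $C\otimes D\to(C/J)\otimes D$; see \cite{EH} or
\cite[Propositions~9.1.4 and~3.7.6]{BO}.

For (ii), consider an approximant $\psi\circ\varphi$ through a
finite-dimensional algebra $E$. The product map $\psi\times\pi$ is
$\ccp$ on $E\otimes_{\max}D=E\otimes D$. Hence
$(\psi\circ\varphi)\times\pi$ is contractive for the minimal norm, and
so is the limit $\theta\times\pi$.

For (iii), recall that completely positive maps $A\to M_d$ correspond to
positive functionals on $M_d(A)$. The functional associated with $\beta$
vanishes on the kernel of $\bigoplus_n\id\otimes\kappa_n$. It is
therefore a weak$^*$ limit of finite sums of vector functionals of the
representations $\id\otimes\kappa_n$ \cite[3.4.1]{Dix}. Each of the
corresponding maps $\beta_i$ vanishes on some $I_n$, and
$\beta_i\to\beta$ pointwise. Finally, conjugate $\beta_i$ by
$\beta_i(1)^{-1/2}$.
\end{proof}

\section{Approximation by periodic orbits}

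\subsection{A transfer theorem for representations}

An inclusion $R\subset M$ of von Neumann algebras is
\emph{co-amenable} if, with $M$ in standard form, $M'$ is the range of a
conditional expectation on $R'$. The expectation need not be normal. We
use the following consequence of \cite[Corollary~A.3]{BMO} and
\cite[Theorem~2.2]{AD}.

\begin{lemma}[{\cite[Lemma~3.1]{ZD1}}]\label{lem:coefficients}
If $R\subset M$ is co-amenable, then $\id_M$ is a point-ultraweak limit
of maps $y\mapsto v^*\alpha(y)v$, where $\alpha\colon M\to M_n(R)$ is
$\ucp$ and $v\in M_{n,1}(M)$ is a contraction.
\end{lemma}

We need this only for commutative $R$. In that case $M$ is injective,
and the lemma can also be deduced from the equivalence of injectivity
and semidiscreteness \cite[\S9.3]{BO}.

\begin{theorem}[Transfer]\label{thm:transfer}
Let $D\subset B$ be a commutative $C^*$-subalgebra such that
$D^{**}\subset B^{**}$ is co-amenable. Let $\kappa\colon A\to B$ be a
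$*$-homomorphism, and let $\kappa_n$ and $I_n$ be as in
Lemma~\ref{lem:basic}{\rm(iii)}. If $\bigcap_nI_n\subset\ker\kappa$,
then $\kappa$ is a point-norm limit of $\ccp$ maps $A\to B$ each of
which vanishes on some $I_n$.
\end{theorem}

\begin{proof}
The $\ccp$ maps $A\to B$ that vanish on some $I_n$ form a convex set,
because the ideals $I_n$ decrease. By the Hahn--Banach theorem it is
enough to approximate $\kappa$ in the point-weak topology. Fix finite
subsets of $A$ and of $B^*$. All approximations below refer to these two
sets.

By Lemma~\ref{lem:coefficients}, we may replace $\kappa$ by
$a\mapsto v^*\alpha(\kappa(a))v$, where $\alpha$ takes values in
$M_n(D^{**})$. The spectrum of $D^{**}$ is totally disconnected. Choose
a fine clopen partition of it, with characteristic functions
$p_1,\dots,p_s$, and one point in each part. Evaluating
$\alpha\circ\kappa$ at these points gives $\ucp$ maps
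$\beta_j\colon A\to M_n$ that vanish on $\ker\kappa$, and
$\sum_j\beta_j(a)\otimes p_j$ is close to $\alpha(\kappa(a))$ in norm on
the finite set. Put $\beta=\bigoplus_j\beta_j$, and let $v'$ be the
column with blocks $(1\otimes p_j)v$. Then $v'$ is a contraction and
\[
  v^*\Bigl(\sum_j\beta_j(a)\otimes p_j\Bigr)v=v'^*\beta(a)v' .
\]

By Kaplansky density, $v'$ is a strong$^*$ limit of contractive columns
over $B$. We may therefore replace it by such a column $b$. Finally,
Lemma~\ref{lem:basic}(iii) allows us to replace $\beta$ by a $\ucp$ map
$\beta'$ that vanishes on one of the ideals in question. The map
$a\mapsto b^*\beta'(a)b$ is the required approximant.
\end{proof}

\subsection{The Bernoulli shift}\label{sec:bernoulli}

From now on $\F=\F_2$, with basis $a_1,a_2$ and identity $e$. Let $S$ be
a finite set with at least two elements, and let
$X=S^{\F\times\{1,2\}}$ carry the uniform product measure $\mu$. The
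group $\F$ acts by $(wx)(wv,i)=x(v,i)$. Put
\[
  A=C(X)\rtimes\F,\qquad A_\red=C(X)\rtimes_\red\F ,
\]
with canonical unitaries $u_w$. The Koopman representation $\kappa$ of
$A$ on $L^2(X,\mu)$ sends $C(X)$ to multiplication operators and $u_w$
to $f\mapsto f(w^{-1}\,\cdot\,)$. The constant function $\Omega=1$ is a
cyclic vector, and we denote its vector state by $\omega$.

Identify $S^2$ with $\Z/m\Z$, where $m=|S|^2$. Then $X$ is a compact
abelian group with dual $\Lambda=\bigoplus_\F\Z/m\Z$. Hence $A=C^*(W)$
and $A_\red=C^*_\red(W)$ for $W=\Lambda\rtimes\F=(\Z/m\Z)\wr\F$. Under
the Fourier transform $L^2(X,\mu)=\ell^2(\Lambda)$, the group $\Lambda$
acts by translations and $\F$ acts by shifts. Let $D=\ell^\infty(\Lambda)$,
and let $B\subset\BH(\ell^2(\Lambda))$ be the $C^*$-algebra generated by
$D$ and $\kappa(A)$. It contains the compact operators.

\begin{proposition}\label{prop:coamenable}
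The inclusion $D^{**}\subset B^{**}$ is co-amenable.
\end{proposition}

\begin{proof}
We first attach probability measures on $\F$ to the elements of
$\Lambda$, using weights as in \cite[\S15.3]{BO}. For $\xi\neq0$, put
\[
  \|\xi\|=\sum_{v\in\supp\xi}(1+|v|),\qquad
  p_\xi=\frac1{\|\xi\|}\sum_{v\in\supp\xi}(1+|v|)\,\delta_v ,
\]
and let $p_0=\delta_e$. As $\xi$ leaves the finite subsets of $\Lambda$,
we have $\|\xi\|\to\infty$ and $|\supp\xi|/\|\xi\|\to0$. Hence
$p_\xi(F)\to0$ for every finite $F\subset\F$. Moreover, for
$\zeta\in\Lambda$ and $a\in\{a_1,a_2\}$,
\[
  \|p_{\xi+\zeta}-p_\xi\|_1\leq\frac{2\|\zeta\|}{\|\xi\|}\to0,\qquad
  \|p_{a\xi}-ap_\xi\|_1\leq\frac{2|\supp\xi|}{\|\xi\|}\to0 .
\]
Let $r\geq1$. If $|v|\geq r$, let $\eta_r(v)$ be the uniform measure on
the first $r$ vertices of the geodesic from $e$ to $v$. Otherwise let
$\eta_r(v)=\delta_e$. Then $\|\eta_r(av)-a\eta_r(v)\|_1\leq2/r$ when
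$|v|>r$. The probability measures $m_r(\xi)=\sum_vp_\xi(v)\eta_r(v)$ are
supported in the ball of radius $r$ and satisfy
\begin{equation}\label{eq:measures}
  \lim_{\xi\to\infty}\|m_r(\xi+\zeta)-m_r(\xi)\|_1=0,\qquad
  \limsup_{\xi\to\infty}\|m_r(a\xi)-a\,m_r(\xi)\|_1\leq\frac2r .
\end{equation}
Let $d_{r,w}\in D$ be the function $\xi\mapsto m_r(\xi)(w)$.

Now represent $M=B^{**}$ in standard form. Let $e_{\xi\zeta}$ be the
matrix units of $\ell^2(\Lambda)$. The projection
$z=\sum_\xi e_{\xi\xi}$ is central in $M$ and belongs to $D^{**}$, so we
can treat the ranges of $z$ and $1-z$ separately. On the range of $z$,
the map $y\mapsto\sum_\xi e_{\xi0}\,y\,e_{0\xi}$ is a conditional
expectation onto $zM'$.

We work on the range of $1-z$ for the rest of the proof, and omit
$\kappa$ from the notation. Here $c_0(\Lambda)$ acts as zero. Averaging
over the abelian group $\Lambda$, which normalizes $D$, gives a
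conditional expectation from $D'$ onto $Q=(D\cup\Lambda)'$. By the first
relation in \eqref{eq:measures}, each $d_{r,w}$ commutes with $\Lambda$,
and so lies in the center of $Q$. The unitaries $u_w$ normalize $Q$.
Thus
\[
  E_r(y)=\sum_{w\in\F}d_{r,w}\,u_wyu_w^*
\]
defines a $\ucp$ map $Q\to Q$ that fixes $M'$. For $a\in\{a_1,a_2\}$,
the second relation in \eqref{eq:measures} gives
\[
  \|u_aE_r(y)u_a^*-E_r(y)\|
  \leq\Bigl\|\sum_w|u_ad_{r,a^{-1}w}u_a^*-d_{r,w}|\Bigr\|\,\|y\|
  \leq\frac2r\,\|y\| .
\]
Every point-ultraweak cluster point of $(E_r)$ is therefore a
conditional expectation from $Q$ onto $M'$.
\end{proof}

Suppose that $x\in X$ is fixed by a normal subgroup $H$ of finite index
in $\F$. Define a representation $\kappa_x$ of $A$ on $\ell^2(\F/H)$ and
a probability measure $\mu_x$ on $X$ by
\[
  \kappa_x(fu_w)\delta_{vH}=f(wvx)\,\delta_{wvH},\qquad
  \mu_x=\frac1{[\F:H]}\sum_{vH\in\F/H}\delta_{vx} .
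\]

\begin{corollary}\label{cor:orbits}
Let $(x_n)$ be a sequence of such points with $\mu_{x_n}\to\mu$ in the
weak$^*$ topology. Then $\kappa\colon A\to B$ is a point-norm limit of
maps $\psi\circ\rho_n$, where
$\rho_n=\kappa_{x_1}\oplus\dots\oplus\kappa_{x_n}$ and
$\psi\colon\rho_n(A)\to B$ is $\ccp$
\end{corollary}

\begin{proof}
The normalized constant vector for $\kappa_{x_n}$ gives the state
$fu_w\mapsto\int f\,d\mu_{x_n}$. These states converge to
$\omega\circ\kappa$. Since $\Omega$ is cyclic, it follows that
$\bigcap_n\ker\kappa_{x_n}\subset\ker\kappa$. Now apply
Theorem~\ref{thm:transfer} and Proposition~\ref{prop:coamenable}.
\end{proof}

\section{Labellings with finite holonomy}

Let $T$ be the Cayley tree of $\F$. Suppose that $S$ is a symmetric
generating set of a group $\Gamma$, and let $\nu$ be the uniform measure
on $S$. We read $x\in X$ as a labelling of $T$: the edge from $v$ to
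$va_i$ carries $x(v,i)$, and the opposite edge carries its inverse. Let
$c_x(p)\in\Gamma$ be the product of the labels along a path $p$. We
write $c_x(u,v)$ when $p$ is the geodesic from $u$ to $v$. Note that
$c_{wx}(wu,wv)=c_x(u,v)$.

Put $\sigma_x(v)=c_x(e,v)$. If $x$ is fixed by a subgroup $H$, then the
restriction $\phi_x$ of $\sigma_x$ to $H$ is a homomorphism, called the
\emph{holonomy}, and
\[
  \sigma_x(hv)=\phi_x(h)\sigma_x(v),\qquad h\in H,\ v\in\F .
\]
The aim of this section is the following result.

\begin{proposition}\label{prop:group}
There are a residually finite group $G$ with a finite symmetric
generating set $S$, normal subgroups $H_n$ of finite index in $\F$, and
labellings $x_n\in X$ fixed by $H_n$, such that
\begin{enumerate}
\item[\rm(i)] $\|\lambda(\nu)\|<1/3$, where $\lambda$ is the left
  regular representation of $G$;
\item[\rm(ii)] $\mu_{x_n}\to\mu$ in the weak$^*$ topology;
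\item[\rm(iii)] $\phi_{x_n}(H_n)$ is a finite subgroup of $G$ for every
  $n$.
\end{enumerate}
\end{proposition}

\subsection{Quasi-geodesics and random walks}

\begin{lemma}\label{lem:straight}
There is an integer $K\geq200$ with the following property. Let $\Gamma$
be a group whose Cayley graph has $L$-slim triangles, where $L\geq1$.
Call a sequence $\gamma\colon\Z\to\Gamma$ \emph{straight} if consecutive
terms are at distance at most one and
\[
  d(\gamma(s),\gamma(t))\geq|s-t|/20
  \quad\text{whenever } L\leq|s-t|\leq KL .
\]
Then every straight sequence satisfies
$|s-t|\leq K\bigl(d(\gamma(s),\gamma(t))+KL\bigr)$ for all $s,t$. Two
straight sequences at finite Hausdorff distance are at Hausdorff
distance at most $KL$.
\end{lemma}

\begin{proof}
Interpolate along edges, and divide the metric and the parameter by $L$.
The space then has $1$-slim triangles, and a straight sequence becomes a
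$K$-local $(20,3)$-quasi-geodesic. For $K$ larger than an absolute
constant, the local-to-global theorem shows that it is a quasi-geodesic
with absolute constants. Stability of quasi-geodesics then bounds the
Hausdorff distance by an absolute constant. Both results can be found in
\cite[Chapter~3]{CDP}. Increase $K$ so that it exceeds these constants.
\end{proof}

Fix an integer $k$ such that $q=2k^2\geq4^{150K^6}$. Let
$\Gamma_0=P_1*\dots*P_k$, where each $P_j$ is free of rank $k$. Let $S$
consist of the free generators and their inverses, so that $|S|=q$.
Quotients of $\Gamma_0$ carry the word metric given by $S$. The ball
$\mathsf B(r)$ of radius $r$ in such a quotient has at most
$(q+1)^r\leq q^{2r}$ elements.

A collection of subgroups $(P_j)$ is \emph{almost malnormal} if
$P_i\cap tP_jt^{-1}$ is finite unless $i=j$ and $t\in P_i$. We call a
quotient $\Gamma$ of $\Gamma_0$ \emph{admissible} if it is hyperbolic
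and virtually compact special, and $P_1,\dots,P_k$ embed in it as an
almost malnormal collection of quasiconvex subgroups. The free group
$\Gamma_0$ is admissible.

\begin{lemma}\label{lem:walk}
Let $\Gamma$ be admissible, and let $Z_n$ be a product of $n$
independent elements with law $\nu$. Let $Y$ be one of the $\Gamma$-sets
$\Gamma$ and $\Gamma/P_j$, or a nontrivial conjugacy class. Then
$\mathbb P(Z_ny=y')\leq q^{-n/5}$ for all $y,y'\in Y$.
\end{lemma}

\begin{proof}
We claim that all but at most one of the groups $P_i$ act freely on $Y$.
For $Y=\Gamma$ this is clear. For $Y=\Gamma/P_j$ and $i\neq j$, the
stabilizers are finite subgroups of the free group $P_i$. If a
nontrivial element of $P_i$ commutes with $b$, then
$P_i\cap bP_ib^{-1}$ is infinite, so $b\in P_i$. A nontrivial conjugacy
class meets at most one of the $P_i$, again by almost malnormality. This
proves the claim.

The measure $\nu$ is the average of the step distributions of the simple
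random walks on the $P_i$. By Kesten's formula \cite{Kes}, its norm on
$\ell^2(Y)$ is at most
\[
  \frac1k+\frac{\sqrt{2k-1}}k\leq\frac2{\sqrt k}\leq q^{-1/5}. \qedhere
\]
\end{proof}

\subsection{Random labellings}

We use the graphs of Margulis \cite{Mar}. Embed $\F$ in
$\mathrm{SL}_2(\Z)$ by sending $a_1$ and $a_2$ to
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. For an
integer $N\geq3$, let $H=H(N)$ be the kernel of reduction modulo $N$,
and let $g_H$ be the minimal length of a nontrivial element of $H$.
Since $H$ is normal, each of its nontrivial elements moves each vertex
of $T$ by at least $g_H$. A word of length $n$ has entries of absolute
value at most $3^n$, so $N\leq3^{g_H}+1$. It follows that
$g_H\to\infty$ as $N\to\infty$, and that
\begin{equation}\label{eq:girth}
  [\F:H]\leq N^3\leq4^{3g_H} .
\end{equation}
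Label the edges of the finite graph $\Theta=H\backslash T$ independently
with law $\nu$. This gives a random point $x\in X$ fixed by $H$.

\begin{lemma}\label{lem:random}
Let $\Gamma$ be admissible and let $f\in C(X)$ be locally constant. As
$N\to\infty$, the integral $\int f\,d\mu_x$ converges in probability to
$\int f\,d\mu$. Moreover, with probability tending to one,
$\phi_x\colon H\to\Gamma$ is injective, its image is quasiconvex, and
the collection $\phi_x(H),P_1,\dots,P_k$ is almost malnormal.
\end{lemma}

\begin{proof}
For large $N$, each of the random variables $f(vx)$, $vH\in\F/H$, has
mean $\int f\,d\mu$. Each is independent of all but a bounded number of
the others. The variance of their average thus tends to zero, which
proves the first assertion.

We now omit the subscript $x$. Put $L=\lfloor g_H/K^6\rfloor$. We take
$N$ so large that $L\geq1$, the Cayley graph of $\Gamma$ has $L$-slim
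triangles, and the $P_j$ are $L$-quasiconvex. Let
$\mathsf B_1=\mathsf B(2KL)$ and $\mathsf B_2=\mathsf B(4K^3L)$.
Consider the following conditions on reduced paths $p,p'$ in $\Theta$.
\begin{enumerate}
\item[(1)] If $L\leq|p|\leq KL$, then $|c(p)|>|p|/20$.
\item[(2)] If $|p|=K^2L$, then
  $c(p)\notin\mathsf B_1P_j\mathsf B_1$ for all $j$.
\item[(3)] If $|p|=K^2L$, $|p'|\leq2K^3L$, and $p,p'$ have no edge in
  common, then $c(p)\notin\mathsf B_1c(p')\mathsf B_1$.
\item[(4)] If $|p|=K^4L$ and $1\neq b\in\mathsf B_2$, then
  $c(p)^{-1}b\,c(p)\notin\mathsf B_2$.
\end{enumerate}
All these paths are shorter than $g_H$, so $c(p)$ has the law of
$Z_{|p|}$. In (3) it is also independent of $c(p')$. Fix $p$, $p'$, and
$j$. By Lemma~\ref{lem:walk} and the bound on balls, the four conditions
fail with probability at most
\[
  q^{|p|/10-|p|/5},\qquad q^{8KL-K^2L/5},\qquad q^{8KL-K^2L/5},\qquad
  q^{16K^3L-K^4L/5},
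\]
respectively. Each of these numbers is at most $q^{-L/10}$. By
\eqref{eq:girth} and the inequality $g_H\leq2K^6L$, there are at most
$4^{7K^6L}$ reduced paths of length at most $K^4L$ in $\Theta$. Hence
the probability that one of the conditions fails somewhere is at most
\[
  (k+3)\,4^{14K^6L}q^{-L/10}\leq(k+3)\,4^{-K^6L},
\]
which tends to zero. We assume from now on that (1)--(4) hold.

By (1), the restriction of $\sigma$ to each line of $T$ is straight.
Lemma~\ref{lem:straight} gives
\begin{equation}\label{eq:qi}
  d_T(u,v)\leq K\bigl(d(\sigma(u),\sigma(v))+KL\bigr),\qquad u,v\in T .
\end{equation}
Thus $\sigma$ is an equivariant quasi-isometric embedding. Since $H$ is
torsion-free and acts cocompactly on $T$, the holonomy $\phi$ is
injective and has quasiconvex image.

Suppose that $\phi(h)\in tP_jt^{-1}$ for some $h\neq e$, and let
$\ell\subset T$ be the axis of $h$. Then $\sigma(\ell)$ is at finite
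Hausdorff distance from the subset $\{\phi(h)^nt:n\in\Z\}$ of $tP_j$. A
limit of geodesics from $\phi(h)^{-n}t$ to $\phi(h)^nt$ is a geodesic
line in the $L$-neighborhood of $tP_j$, at finite Hausdorff distance
from $\sigma(\ell)$. By Lemma~\ref{lem:straight}, we obtain
$\sigma(\ell)\subset tP_j\mathsf B_1$. Hence
$c(u,v)\in\mathsf B_1P_j\mathsf B_1$ for all $u,v\in\ell$, contrary
to~(2).

It remains to show that an equation $\phi(h')=t\phi(h)t^{-1}$ with
$h,h'\neq e$ forces $t\in\phi(H)$. Let $\ell$ and $\ell'$ be the axes of
$h$ and $h'$. The straight sequences $t\sigma(\ell)$ and $\sigma(\ell')$
are at finite Hausdorff distance. So for each $u\in\ell$ there is
$u'\in\ell'$ with $d(t\sigma(u),\sigma(u'))\leq KL$. Given $u\in\ell$,
take $v\in\ell$ with $d_T(u,v)=K^2L$. Then
$c(u,v)\in\mathsf B_1c(u',v')\mathsf B_1$, and \eqref{eq:qi} gives
\[
  d_T(u',v')\leq K(K^2L+3KL)\leq2K^3L .
\]
By (3), the images of $[u,v]$ and $[u',v']$ in $\Theta$ meet. Hence
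there is $h_u\in H$ with $d_T(h_uu,u')\leq K^2L+2K^3L$, and therefore
\begin{equation}\label{eq:close}
  d\bigl(t\sigma(u),\phi(h_u)\sigma(u)\bigr)\leq4K^3L,\qquad u\in\ell .
\end{equation}

Now take $u,v\in\ell$ with $d_T(u,v)=K^4L$. Applying \eqref{eq:close} at
both points, we get
\[
  d\bigl(\sigma(h_uu),\sigma(h_vu)\bigr)\leq8K^3L+2K^4L\leq3K^4L .
\]
Then \eqref{eq:qi} shows that $d_T(h_uu,h_vu)<K^6L\leq g_H$, so
$h_u=h_v$. Put $t_0=\phi(h_u)^{-1}t$. By \eqref{eq:close}, both
$b=\sigma(u)^{-1}t_0\sigma(u)$ and
\[
  \sigma(v)^{-1}t_0\sigma(v)=c(u,v)^{-1}\,b\,c(u,v)
\]
belong to $\mathsf B_2$. Condition (4) gives $b=1$, that is,
$t=\phi(h_u)$.
\end{proof}

\subsection{Dehn fillings}

We use the following four results.

\begin{enumerate}
\item[(F1)] A hyperbolic group is hyperbolic relative to a finite
  collection of subgroups if and only if they are quasiconvex and the
  collection is almost malnormal \cite[Theorem~7.11]{Bow},
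  \cite[Proposition~2.36 and Lemma~5.4]{Osi1}.
\item[(F2)] Let $\Gamma$ be hyperbolic relative to $P_0,\dots,P_k$.
  There is a finite subset of $\Gamma\setminus\{1\}$ such that, for all
  normal subgroups $R_j\triangleleft P_j$ avoiding it, the groups
  $P_j/R_j$ embed in $\Gamma/\langle\!\langle R_0,\dots,R_k\rangle\!\rangle$
  and this quotient is hyperbolic relative to them
  \cite[Theorem~1.1]{Osi2}.
\item[(F3)] Let $\Gamma$ be hyperbolic and virtually compact special,
  and let $P_0$ be an almost malnormal quasiconvex subgroup. There is a
  subgroup $\dot P_0$ of finite index in $P_0$ such that
  $\Gamma/\langle\!\langle R\rangle\!\rangle$ is hyperbolic and virtually
  compact special for every finite-index normal subgroup $R$ of $P_0$
  contained in $\dot P_0$. This is Wise's malnormal special quotient
  theorem \cite{Wis}; see also \cite{AGM}.
\item[(F4)] Virtually compact special groups are residually finite
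  \cite{HW}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Fix a sequence $(f_j)$ of locally constant functions that is dense in
$C(X)$. We construct admissible groups $\Gamma_n$, each a quotient of
the preceding one. Given $\Gamma_{n-1}$, use Lemma~\ref{lem:random} to
choose $H_n=H(N)$ and a labelling $x_n$ that satisfies the last
assertion of that lemma, together with
\[
  \Bigl|\int f_j\,d\mu_{x_n}-\int f_j\,d\mu\Bigr|<\frac1n,
  \qquad j\leq n .
\]
This ensures (ii). Let $P_0=\phi_{x_n}(H_n)\subset\Gamma_{n-1}$. By
(F1), $\Gamma_{n-1}$ is hyperbolic relative to $P_0,\dots,P_k$. The free
group $P_0$ is residually finite. It therefore has a finite-index normal
subgroup $R\subset\dot P_0$ that avoids the finite set in (F2). Put
$\Gamma_n=\Gamma_{n-1}/\langle\!\langle R\rangle\!\rangle$. By (F3),
$\Gamma_n$ is hyperbolic and virtually compact special. Apply (F2) with
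$R_0=R$ and $R_1=\dots=R_k=\{1\}$, and then (F1), to see that $\Gamma_n$
is admissible. The holonomy of $x_n$ has finite image in $\Gamma_n$.

By (F4), there is a finite quotient $Q_n$ of $\Gamma_n$ in which the
ball of radius $n$ embeds. Let $G$ be the image of $\Gamma_0$ in
$\prod_{n\geq1}Q_n$. This group is residually finite, and $S$ and the
groups $P_j$ embed in it. Kesten's formula gives
$\|\lambda(\nu)\|\leq\sqrt{2k-1}/k<1/3$. Finally, the map
$\Gamma_0\to\prod_{j\geq n}Q_j$ factors through $\Gamma_n$, and
$\prod_{j<n}Q_j$ is finite. This proves (iii).
\end{proof}

\section{Nuclear representations and their ranges}

Fix $G$, $S$, $H_n$, and $x_n$ as in Proposition~\ref{prop:group}, and
use this set $S$ in Section~\ref{sec:bernoulli}. For $w\in\F$ and
$x\in X$, put $c(w,x)=c_x(w^{-1},e)\in G$. Then
\[
  c(ww',x)=c(w,w'x)\,c(w',x),
\]
and $c(h,x_n)=\phi_{x_n}(h)$ for $h\in H_n$. Let $\chi_{w,g}\in C(X)$ be
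the characteristic function of $\{x:c(w,x)=g\}$. For fixed $w$, these
functions form a finite partition of unity. By the cocycle identity and
the universal property of $A$, there is a $*$-homomorphism
$\Delta\colon A\to A\otimes C^*(G)$ with
\[
  \Delta(f)=f\otimes1,\qquad
  \Delta(u_w)=\sum_{g\in G}u_w\chi_{w,g}\otimes g .
\]
We define
\[
  \theta=(\kappa\otimes\id)\circ\Delta\colon A\to B\otimes C^*(G),\qquad
  \theta_\lambda=(\id\otimes\lambda)\circ\theta\colon
  A\to B\otimes C^*_\red(G).
\]

\subsection{Nuclearity}

\begin{proposition}\label{prop:nuclear}
The $*$-homomorphisms $\theta$ and $\theta_\lambda$ are nuclear.
\end{proposition}

\begin{proof}
We first show that $(\kappa_{x_n}\otimes\id)\circ\Delta$ has
finite-dimensional range. Choose representatives for the cosets of
$H_n$, and regard $(\kappa_{x_n}\otimes\id)\Delta(fu_w)$ as a matrix
over $C^*(G)$ indexed by them. Its entry in position $(v',v)$ vanishes
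unless $wv=v'h$ for some $h\in H_n$. In that case it is a scalar
multiple of
\[
  c(w,vx_n)=c(wv,x_n)\,c(v,x_n)^{-1}
  =c(v',x_n)\,\phi_{x_n}(h)\,c(v,x_n)^{-1}.
\]
By Proposition~\ref{prop:group}(iii), only finitely many elements of $G$
arise in this way, which proves the claim.

By Corollary~\ref{cor:orbits}, $\kappa$ is a point-norm limit of $\ccp$
maps $\psi\circ\rho_n$. Hence $\theta$ is a point-norm limit of the maps
\[
  (\psi\otimes\id)\circ\bigl((\rho_n\otimes\id)\circ\Delta\bigr).
\]
The inner map is a $*$-homomorphism with finite-dimensional range. Thus
$\theta$ is nuclear, and so is $\theta_\lambda$.
\end{proof}

\subsection{Failure of local reflexivity}

Let $\pi_\red\colon A\to A_\red$ be the quotient map.

\begin{lemma}\label{lem:tempered}
\leavevmode
\begin{enumerate}
\item[\rm(i)] There is a $*$-homomorphism
  $\theta_\red\colon A_\red\to B\otimes C^*_\red(G)$ with
  $\theta_\lambda=\theta_\red\circ\pi_\red$.
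\item[\rm(ii)] No state on $A_\red\otimes C^*(G)$ takes the value $1$ at
  all the unitaries $U_w=(\pi_\red\otimes\id)\Delta(u_w)$, $w\in\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $\theta_\lambda$ on $L^2(X,\mu)\otimes\ell^2(G)$, and let
$\omega_g$ be the state of $A$ given by the vector
$\Omega\otimes\delta_g$. The random variable $c(w,\,\cdot\,)$ has law
$\nu^{*|w|}$. Hence
\[
  |\omega_g(u_wf)|=\Bigl|\int\chi_{w,1}\,f\,d\mu\Bigr|
  \leq\|f\|\,\|\lambda(\nu)\|^{|w|} .
\]
For a finite sum $a=\sum_wu_wf_w$ we have $\|f_w\|\leq\|\pi_\red(a)\|$.
Since $\|\lambda(\nu)\|<1/3$, the series
$\sum_{w\in\F}\|\lambda(\nu)\|^{|w|}$ converges. So $\omega_g$ is
bounded for the reduced norm and vanishes on $\ker\pi_\red$. The vectors
$\Omega\otimes\delta_g$ form a cyclic set for $\theta_\lambda$, and (i)
follows.

The canonical conditional expectation
$A_\red\otimes C^*(G)\to C(X)\otimes C^*(G)$ is faithful and annihilates
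$U_w$ for $w\neq e$. Therefore $w\mapsto U_w$ extends to an embedding of
$C^*_\red(\F)$. As $\F$ is not amenable, this proves (ii).
\end{proof}

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:main-proof}
There are an integer $m\geq2$ and, for the group $W=(\Z/m\Z)\wr\F_2$, a
nuclear unital $*$-homomorphism $\theta\colon C^*(W)\to\BH(\ell^2)$
whose range is not locally reflexive.
\end{theorem}

\begin{proof}
We have $A=C^*(W)$ with $m=|S|^2$, and $B\otimes C^*(G)$ acts faithfully
on a separable Hilbert space. By Proposition~\ref{prop:nuclear}, it
remains to show that $C=\theta(A)$ is not locally reflexive.

Let $(G_n)$ be a decreasing sequence of finite-index normal subgroups of
$G$ with trivial intersection. The unit vector
\[
  [G:G_n]^{-1/2}\sum_{y\in G/G_n}\delta_y\otimes\delta_y
  \in\ell^2(G/G_n)\otimes\ell^2(G/G_n)
\]
defines a state on $C^*(G)\otimes C^*(G)$. Its value at $g\otimes g'$ is
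$1$ if $gG_n=g'G_n$, and $0$ otherwise. Take the limit of these states
and tensor it with $\omega$. We obtain a state $\Phi$ on
$B\otimes C^*(G)\otimes C^*(G)$ such that
\[
  \Phi(b\otimes g\otimes g')=
  \begin{cases}\omega(b),&g=g',\\0,&g\neq g'.\end{cases}
\]
Since $\theta(u_w\chi_{w,g})=\kappa(u_w\chi_{w,g})\otimes g$, we have
\begin{equation}\label{eq:invariant}
  \Phi\bigl((\theta\otimes\id)\Delta(u_w)\bigr)
  =\sum_{g\in G}\int\chi_{w,g}\,d\mu=1,\qquad w\in\F .
\end{equation}

On $B\otimes C^*(G)\otimes1$, the state $\Phi$ is the vector state of
$\id\otimes\lambda$ given by $\Omega\otimes\delta_1$. So it vanishes on
$J\otimes1$, where $J=C\cap\ker(\id\otimes\lambda)$. Suppose that $C$ is
locally reflexive. By Lemma~\ref{lem:basic}(i), the restriction of
$\Phi$ to $C\otimes C^*(G)$ factors through $(C/J)\otimes C^*(G)$. But
$C/J=\theta_\red(A_\red)$ by Lemma~\ref{lem:tempered}(i). Composing with
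$\theta_\red\otimes\id$, we get a state on $A_\red\otimes C^*(G)$. By
\eqref{eq:invariant}, it takes the value $1$ at every $U_w$. This
contradicts Lemma~\ref{lem:tempered}(ii).
\end{proof}

\begin{corollary}[Corollary~\ref{cor:main}]
There is a nuclear unital $*$-homomorphism $C^*(\F_3)\to\BH(\ell^2)$
whose range is not exact, which does not induce a nuclear map on the
quotient by its kernel, and which does not factor by $*$-homomorphisms
through a locally reflexive $C^*$-algebra.
\end{corollary}

\begin{proof}
The group $W$ has three generators, so we may compose $\theta$ with a
surjection $C^*(\F_3)\to C^*(W)$. The composition is nuclear and has
range $C$. Since $C$ is not locally reflexive, it is not exact, and
therefore none of its faithful representations is nuclear. A
factorization through a locally reflexive algebra would exhibit $C$ as a
quotient of a subalgebra of that algebra, and $C$ would then be locally
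reflexive.
\end{proof}

\subsection{The reduced group \texorpdfstring{$C^*$}{C*}-algebra}

\begin{theorem}[Theorem~\ref{thm:reduced}]
The $*$-homomorphism $\theta_\red\colon C^*_\red(W)\to
B\otimes C^*_\red(G)$ is not nuclear, while its composition with
$C^*(W)\to C^*_\red(W)$ is nuclear.
\end{theorem}

\begin{proof}
The composition is $\theta_\lambda$, which is nuclear by
Proposition~\ref{prop:nuclear}. Let $\lambda'$ be the right regular
representation of $G$. On $L^2(X,\mu)\otimes\ell^2(G)$, the operators
$1\otimes\lambda'(g)$ commute with $B\otimes C^*_\red(G)$. If
$\theta_\red$ were nuclear, Lemma~\ref{lem:basic}(ii) would give a
representation of $A_\red\otimes C^*(G)$ in which $U_w$ acts as
\[
  \sum_{g\in G}\kappa(u_w\chi_{w,g})\otimes\lambda(g)\lambda'(g).
\]
All these operators fix $\Omega\otimes\delta_1$, which is impossible by
Lemma~\ref{lem:tempered}(ii).
\end{proof}

\end{document}
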